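\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\title{On 1D Cubic Schr\"odinger Systems in Almost Critical Spaces: Global Solutions without Integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\eps{\epsilon}
\def\les{\lesssim}
\def\one{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
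\newtheorem{rem}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We prove that every gauge invariant Hamiltonian cubic system $iu_t+u_{xx}=\partial_{\bar u}G(u)$ on the line is globally well-posed for large data in the modulation spaces $M_{2,p}$, $2\le p<\infty$ (see Theorem \ref{global}). This is the whole subcritical range. No sign condition is imposed, and a Hartree term may be added. For the scalar cubic equation the result was known through complete integrability. The main step shows that data of size $\eps$ stay of size $\eps$ up to time $\eps^{-K}$, for every $K$ (see Theorem \ref{long}). It combines a long time form of S. Guo's endpoint restriction estimate with a correction of the frequency localized mass by a concave envelope (see Lemmas \ref{restr} and \ref{flux}).
\end{abstract}

\section{Introduction and statement of the main result}

We study the Cauchy problem
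\begin{equation}\label{main}
\left\{\begin{array}{ll}
iu_t+u_{xx}=F(u), & u:\R\times\R\to\C^d,\\
u(0,x)=u_0(x),
\end{array}\right.
\end{equation}
with the nonlinearity
\begin{equation}\label{F}
F(u)=\partial_{\bar u}G(u)+(V*|u|^2)u.
\end{equation}
Here $G$ is a real polynomial, homogeneous of degree two in $u$ and of degree two in $\bar u$. The kernel $V\in L^1(\R)$ is real and even, and $xV'$ is a finite measure. A basic example is
\begin{equation}\label{ex}
i\partial_tu_1+\partial_x^2u_1=-(|u_1|^2+\alpha|u_2|^2)u_1,\qquad
i\partial_tu_2+\partial_x^2u_2=-(\alpha|u_1|^2+|u_2|^2)u_2,
\end{equation}
which for $\alpha=2/3$ describes a birefringent optical fibre. The argument of Tsutsumi \cite{Ts} gives global solutions for data in $L^2$. Our concern is data of infinite mass, for which three features of the equation matter.

{\bf Scaling:} The map $u\mapsto\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$ preserves the equation, except that $V$ becomes $\lambda^{-1}V(x/\lambda)$. It leaves $\|\hat u_0\|_{L^\infty}$ and the total variations of $V$ and $xV'$ unchanged.

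{\bf Galilean invariance:} The map $u\mapsto e^{i(cx-c^2t)}u(t,x-2ct)$ preserves the equation and translates frequencies.

{\bf Conservation laws:} Mass, momentum and energy are conserved, but none of them is finite below $L^2$. In general no others are available. For instance, \eqref{ex} is known to be integrable only for $\alpha=0,1$, see \cite{ZS}.

The two symmetries lead to the modulation spaces. Fix $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$ and $\sum_{n\in\Z}\beta(\xi-n)=1$. Put $D=-i\partial_x$, $P_n=\beta(D-n)$ and
$$\|u\|_{M_{2,p}}:=\Big(\sum_{n\in\Z}\|P_nu\|_{L^2}^p\Big)^{1/p}.$$
Then $M_{2,2}=L^2$, and $p=\infty$ is the critical exponent. The local theory for all finite $p$ comes from the following estimate of S. Guo.

\begin{thm}[{\cite[Theorem 4.1]{Guo}}]\label{guo}
Let $2\le p<\infty$, and let $X_p$ have the norm $\big\|\|\one_{[n,n+1]}(D)u\|_{U^2_\Delta([0,T])}\big\|_{l^p_n}$, where $U^2_\Delta$ is the atomic space adapted to $e^{it\partial_x^2}$. Then
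$$\Big\|\int_0^te^{i(t-t')\partial_x^2}(u\bar vw)(t')\,dt'\Big\|_{X_p}\le C(T)\|u\|_{X_p}\|v\|_{X_p}\|w\|_{X_p},$$
where $C(T)\to0$ as $T\to0$.
\end{thm}

The space $X_p$ is translation invariant, so this applies to every term of \eqref{F}. Hence \eqref{main} is locally well-posed in $M_{2,p}$, for a time depending only on the norm of the data. For the integrable scalar equation, Oh and Wang showed that these solutions are global.

\begin{thm}[\cite{OW}]
The equation $iu_t+u_{xx}=\pm|u|^2u$ is globally well-posed in $M_{2,p}$ for $2\le p<\infty$.
\end{thm}

Their proof uses the Lax pair. So do the well-posedness theorem in $H^s$, $s>-1/2$, of Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} and the a priori bounds of Klaus \cite{Kl}.

Without integrability, large data of infinite mass have been treated by splitting off an $L^2$ part, following Vargas and Vega \cite{VV}. This works only close to $L^2$. Gr\"unrock \cite{Gr} reaches $\hat u_0\in L^p$ with $p<5/2$, and \cite{BDS} applies the method to Hartree equations. For scalar \emph{defocusing} equations, Ifrim and Tataru \cite{IT1} obtained global bounds for small $L^2$ data from interaction Morawetz identities. Ifrim, Martinez and Tataru \cite{IMT} extended these bounds to data that are small in $H^s$, $s>-1/2$. Both papers rely on a global $L^6$ estimate, which is false when there are solitons.

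To our knowledge, it has remained open whether the global theory reaches the scaling threshold for equations such as \eqref{ex}. We show that it does.

\begin{thm}\label{global}
Let $F$ be as in \eqref{F} and $2\le p<\infty$. For every $u_0\in M_{2,p}$, the local solution of \eqref{main} extends to $u\in C(\R;M_{2,p})$. On each bounded time interval it depends on $u_0$ in a Lipschitz way, on bounded sets of data. For every $\sigma>0$,
\begin{equation}\label{growth}
\|u(t)\|_{M_{2,p}}\le C(1+|t|)^\sigma\|u_0\|_{M_{2,p}},
\end{equation}
where $C$ depends only on $F$, $p$, $\sigma$ and an upper bound for $\|u_0\|_{M_{2,p}}$.
\end{thm}

\begin{rem}
By the H\"older and Hausdorff--Young inequalities, the theorem covers all data with $\hat u_0\in L^p$, $2\le p<\infty$, and all data in $L^q$, $1<q\le2$. Unlike \cite{OW}, we do not obtain a bound that is uniform in time.
\end{rem}

Dilation by $\lambda$ reduces the data to size $\eps=\lambda^{-1/p}$ and turns unit time into time $\eps^{-2p}$. To reach every $p$, we therefore have to control small solutions for an arbitrary power of $1/\eps$. We do this for a wider class of equations.

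\begin{defi}\label{adm}
We call $F(u)=\cN(u,u,u)$ admissible if
$$\cN(u_1,u_2,u_3)=\cN_0(u_1,u_2,u_3)+\big(V*(u_1\cdot\bar u_2)\big)u_3,$$
where $V$ is as above and $\cN_0$ has the following two properties. It is a translation invariant trilinear operator in $u_1,\bar u_2,u_3$, whose symbol is smooth and bounded together with each derivative. It conserves mass and momentum, that is, for all Schwartz $w$,
$$\im\int\cN_0(w,w,w)\cdot\bar w\,dx=\im\int\cN_0(w,w,w)\cdot\overline{Dw}\,dx=0.$$
\end{defi}

This class contains \eqref{F}. Galilean transformations preserve it, with the same bounds.

\begin{thm}\label{long}
Let $F$ be admissible, $2\le p<\infty$, and let $K\ge1$ be an integer. There are $\eps_0,C>0$ with the following property. If $u_0\in H^\infty$ and $\|u_0\|_{M_{2,p}}\le\eps\le\eps_0$, then the solution exists on $I=[-\eps^{-K},\eps^{-K}]$. There is a sequence $a$ with $\|a\|_{l^p}\le C\|u_0\|_{M_{2,p}}$ such that
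$$\|P_nu\|_{L^\infty(I;L^2)}\le a_n,\qquad
\big\||P_ju||P_lu|\big\|_{L^2(I\times\R)}\le\frac{a_ja_l}{|j-l|^{1/2}}\quad\text{for }|j-l|\ge C.$$
The solution map extends to a Lipschitz map from the ball of radius $\eps$ in $M_{2,p}$ to $C(I;M_{2,p})$. The constants depend on $V$ only through the total variations of $V$ and $xV'$.
\end{thm}

\begin{rem}
The closest earlier result is due to Ifrim and Tataru \cite{IT2}. For scalar equations with symbols of the same regularity, no sign condition, and $L^2$ data of size $\eps$, they prove a lifespan of order $\eps^{-8}$. Their frequency localized and bilinear bounds hold on intervals of length $\eps^{-6}$. They assume no exact conservation law, and they conjecture that $\eps^{-8}$ is sharp for generic focusing symbols. Theorem \ref{long} does not bear on that conjecture. It shows that no such threshold exists once mass and momentum are conserved, even for data of infinite mass.
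\end{rem}

The proof has two parts. For interactions between distant frequencies we use the main idea of \cite{Guo}. We cut the solution into unit frequency pieces and sum in $l^p$. One factor gains from its high modulation, and two others are handled by an endpoint restriction estimate. The loss in that estimate is logarithmic, so it is harmless for every $p<\infty$. A soliton is not bounded in $U^2_\Delta$ over long times, and we therefore prove the restriction estimate in larger spaces.

Interactions between nearby frequencies need a new argument, because they are not perturbative. They leave $\int\chi|\hat u|^2d\xi$ unchanged wherever the weight $\chi$ is affine, by conservation of mass and momentum. We replace $\chi$ by a weight that bends only at frequencies near which $|\hat u|^2$ has small averages on every scale. These frequencies move with time. We choose them as the contact points of a concave envelope, and then their motion contributes nothing to the time derivative.

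Several tools are borrowed. The envelope is a form of the classical rising sun lemma. The orthogonality in Lemma \ref{restr} is that of Fefferman \cite{Fe} and C\'ordoba \cite{Co}. Bilinear estimates were derived from local conservation laws in \cite{PV} and \cite{IT1}, and in div--curl form in \cite{WZ}. Uniformity of these estimates under translations, and the way we measure source terms, follow \cite{IT1} and \cite{IMT}.

\medskip
{\bf Notations:} We write $\cL=i\partial_t+\partial_x^2$, $\langle x\rangle=(1+x^2)^{1/2}$ and $(f,g)=\int f\cdot\bar g\,dx$. The Fourier transform is unitary. The spectrum of a function is the support of its Fourier transform in $x$. For sequences, $\|a\|_{p,s}=\|\langle n\rangle^sa_n\|_{l^p}$, and only $s=0,2$ will occur.

Implicit constants may depend on $d,p,K$ and the bounds on $F$. They never depend on $\eps$, on the time interval or on the solution. The number $\eps$ is small in terms of all these constants.

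Fix an even $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$, and put
$$v_{c,r}:=\varphi\big((D-c)/r\big)v.$$

For $g\ge0$ we write $g^\sharp$ for a spatial convolution $\kappa*g$, where $\kappa$ is a positive measure of mass $O(1)$. This measure may change from line to line, and may depend on $F$, $\eps$ and the scales in use. It never depends on time or on the point of evaluation. Note that $(g^\sharp)^2\le(g^2)^\sharp$.

\medskip
{\bf Organization of paper:} Section 2 introduces the function spaces. Section 3 contains the bilinear and restriction estimates, and Section 4 the trilinear estimate. Sections 5 and 6 treat a bounded window of frequencies. The two theorems are proved in Section 7.

\section{The $S_n$ and $Z_n$ spaces}

Fix $\vartheta\approx\langle x\rangle^{-2}$ with integral one and spectrum in $[-1,1]$. It can be obtained by convolving $\langle x\rangle^{-2}$ with a nonnegative Schwartz function having such a spectrum. Let $\vartheta_r(x)=r\vartheta(rx)$.

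If $\psi$ has spectrum in $[-2r,2r]$, then $\psi$ and $\psi_x/r$ are convolutions of $\psi$ with rescaled Schwartz functions. Since $\vartheta*\vartheta\les\vartheta$, there is an absolute integer $C_0$ such that
\begin{equation}\label{bern}
|\psi|^2\le C_0\,\vartheta_r*|\psi|^2,\qquad 2\vartheta_r*(|\psi||\psi_x|)\le C_0r\,\vartheta_r*|\psi|^2.
\end{equation}
We will use this together with the identity
\begin{equation}\label{cons}
\partial_t(\psi_1\cdot\bar\psi_2)=i\partial_x(\partial_x\psi_1\cdot\bar\psi_2-\psi_1\cdot\partial_x\bar\psi_2)-i\cL\psi_1\cdot\bar\psi_2+i\psi_1\cdot\overline{\cL\psi_2}.
\end{equation}
The following integers depend only on $K$:
\begin{gather*}
L=\max(2000,2C_0),\qquad N=10(K+1),\qquad n_*=4NK,\\
A=3(1026n_*+C_0+1),\qquad W_1=20LA(n_*+1),\qquad H_0=100W_1.
\end{gather*}
The parameters that depend on $\eps$ are
$$\mu_0=\eps^{-1/2},\qquad \eta=\eps^{1/(2N)},\qquad r_0=\eps^{K+1},\qquad \ell=\ln(1/\eps).$$
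For any fixed $C$ and small $\eps$ we have $(C\eta)^{n_*}\le\eta^{n_*/2}=\eps^K$.

The modulation is the quantity $|\tau+\xi^2|$. For $\mu\ge1$, let $Q_{\le\mu}$ have the symbol $\varphi((\tau+\xi^2)/\mu)$, and let $Q_{>\mu}=1-Q_{\le\mu}$. Put $Q_1=Q_{\le1}$, and $Q_\mu=Q_{\le\mu}-Q_{\le\mu/2}$ for dyadic $\mu\ge2$.

\begin{defi}
For a function $\psi$ on $\R^2$, let $\|\psi\|_{S_n}^2$ be the infimum of $\|\rho\|_{L^\infty}+\|E\|_{L^1(\R)}$ over all real $\rho\in W^{1,1}_{loc}(\R^2)$ and all $E\ge0$ such that, almost everywhere,
\begin{equation}\label{cert}
\rho_x\ge|\psi|^2,\qquad |\rho_t+2n\rho_x|\le A\rho_x+E(t).
\end{equation}
Further, let
$$\|\psi\|_{Z_n}:=\|\psi\|_{S_n}+\sup_{\mu\ge1}\frac{\|Q_{>\mu}\psi\|_{L^2L^2}}{\omega(\mu)},\qquad
\omega(\mu):=\mu^{-1/2}\big(1+(\mu_0/\mu)^K\big).$$
\end{defi}

Condition \eqref{cert} says that the mass of $\psi$ moves with velocity $2n+O(A)$, up to an integrable source. Pairs $(\rho,E)$ can be added, and convolved with positive measures. Since $|\sum\psi_k|^2\le(\sum c_k)\sum c_k^{-1}|\psi_k|^2$ for $c_k>0$, the triangle inequality holds in $S_n$ for countable sums. The $S_n$ norm is monotone in $|\psi|$, and $\|\psi\|_{L^\infty L^2}^2\le2\|\psi\|_{S_n}^2$. Convolution with a finite measure on $\R^2$ is bounded on both $S_n$ and $Z_n$.

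\begin{prop}\label{lin}
Let $\psi$ have spectrum in $[n-1,n+1]$.

(i) The operators $Q_{\le\mu}$ and $Q_\mu$ act on $\psi$ by convolution with kernels of norm $O(1)$ in $L^1(\R^2)$. So does $\mu\cL^{-1}$, if $\psi$ has modulation in $[\mu/2,2\mu]$.

(ii) If $\psi$ has modulation at most $2\mu$, then $\|\psi\|_{Z_n}\les\mu^{1/2}\|\psi\|_{L^2L^2}$.

(iii) For a time interval $I$ and $t_0\in I$, we have $\|\one_I\psi\|_{Z_n}\les\|\psi\|_{Z_n}$ and
$$\|\one_I\psi\|_{Z_n}\les\|\psi(t_0)\|_{L^2}+\|\cL\psi\|_{L^1(I;L^2)}.$$
\end{prop}

\pf{Proposition \ref{lin}} The kernel of $e^{it\partial_x^2}\varphi(D-n)$ has $L^1$ norm $O(\langle t\rangle)$, uniformly in $n$. Each kernel in (i) is this one multiplied by $\mu k(\mu t)$, with $k$ a Schwartz function. This proves (i).

Next take $\rho=C_0\int_{-\infty}^x\vartheta*|\psi|^2$. By \eqref{bern} and \eqref{cons}, after a Galilean transformation,
$$\|\psi\|_{S_n}^2\les\|\psi\|_{L^\infty L^2}^2+\iint|\psi||\cL\psi|.$$
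This and Bernstein's inequality in time give (ii).

The commutator $[Q_{\le\mu},\one_I]$ maps $L^\infty L^2$ to $L^2L^2$ with norm $O(\mu^{-1/2})$, because $\|\one_I(\cdot-t)-\one_I\|_{L^2}\les|t|^{1/2}$. This gives the first bound in (iii). For the second, continue $\psi$ outside $I$ as a free wave. Then use the last display, and the fact that $\cL^{-1}Q_{>\mu}$ maps $L^1L^2$ to $L^2L^2$ with norm $O(\mu^{-1/2})$.\epf

\section{Bilinear Estimates}

\begin{prop}\label{jac}
Let $I$ be a compact interval, and let $\rho,\rho'$ be bounded Lipschitz functions on $I\times\R$ with $\rho_x,\rho'_x\in L^\infty L^1$. Suppose that $|\rho'_t|\le k(t,x)+E'(t)$ with $k\in L^1(I\times\R)$. Then
$$\Big|\iint_{I\times\R}(\rho_t\rho'_x-\rho_x\rho'_t)\Big|\les\|\rho\|_{L^\infty}\big(\|\rho'_x\|_{L^\infty L^1}+\|E'\|_{L^1(I)}\big).$$
\end{prop}

\pf{Proposition \ref{jac}} The integrand equals $\partial_t(\rho\rho'_x)-\partial_x(\rho\rho'_t)$. Integrate it against $\varphi(x/X)$ and let $X\to\infty$. The contribution of $k$ is $O(1/X)$.\epf

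\begin{cor}[Bilinear estimate]\label{bil}
If $|j-l|\ge2A$, then
$$\big\||\psi||\psi'|\big\|_{L^2L^2}\les|j-l|^{-1/2}\|\psi\|_{S_j}\|\psi'\|_{S_l}.$$
\end{cor}

\pf{Corollary \ref{bil}} Assume $l>j$. Take $(\rho,E)$ and $(\rho',E')$ as in \eqref{cert} for the two functions, and mollify them. Then
$$\rho_t\rho'_x-\rho_x\rho'_t\ge2(l-j-A)\rho_x\rho'_x-E\rho'_x-E'\rho_x.$$
Also $\int\rho_x\,dx\le2\|\rho\|_{L^\infty}$, and likewise for $\rho'$. Apply Proposition \ref{jac}, and remove the mollification by Fatou's lemma.\epf

The next lemma takes the place of the endpoint restriction estimate of \cite{Guo}. It holds on the whole time axis, with the diagonal terms left out.

\begin{lem}\label{restr}
Let $\mu_0\les\Delta\les H$, and let $\mathcal P$ be a set of $O(H)$ pairs of integers $(j,l)$ with $|j-l|\approx\Delta$. Let $\psi_j,\psi'_j$ be scalar functions with spectrum in $[j-1,j+1]$, and let $|\gamma_{jl}|\les1$. If $j+l$ is constant on $\mathcal P$, then
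$$\Big\|\sum_{\mathcal P}\gamma_{jl}\psi_j\psi'_l\Big\|_{L^2L^2}\les\frac{\ln H}{\Delta^{1/2}}\Big(\sum_{\mathcal P}\|\psi_j\|_{Z_j}^2\|\psi'_l\|_{Z_l}^2\Big)^{1/2}.$$
If $j-l$ is constant on $\mathcal P$, the same bound holds with $\psi_j\overline{\psi'_l}$ on the left.
\end{lem}

\pf{Lemma \ref{restr}} Call the last factor on the right $\Sigma$. Let $Y_\mu$ be the sum on the left with $Q_{\le\mu}$ applied to every function, where $\mu=\Delta,2\Delta,4\Delta,\dots$.

Suppose that both factors of a product have modulation $O(\mu)$. In the two cases of the lemma, its space-time Fourier transform is supported where
$$\tau+\frac{\xi^2}2=-\frac{(j-l)^2}2+O(\mu),\qquad\text{respectively}\qquad\frac\tau\xi=-(j+l)+O\Big(\frac\mu\Delta\Big).$$
As $(j,l)$ runs over $\mathcal P$, these sets overlap at most $O(\min(\mu/\Delta,H))$ times. Hence Corollary \ref{bil} gives $\|Y_\Delta\|_{L^2L^2}\les\Delta^{-1/2}\Sigma$.

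Each summand of $Y_{2\mu}-Y_\mu$ is a sum of two products in which one factor carries $Q_{\le2\mu}-Q_{\le\mu}$. Put this factor in $L^2L^2$ and the other in $L^\infty L^\infty$. Since $\omega(\mu)\les\mu^{-1/2}$ in our range,
$$\|Y_{2\mu}-Y_\mu\|_{L^2L^2}\les\min(\mu/\Delta,H)^{1/2}\mu^{-1/2}\Sigma.$$
Summation over $\mu$ completes the proof.\epf

\section{Trilinear Estimate for Distant Frequencies}

Suppose that $w_1,w_2,w_3$ have spectra in intervals of length $O(1)$. Cut off the symbol of $\cN_0$ smoothly near these intervals. This shows that every component of $\cN(w_1,w_2,w_3)(x)$ is a finite sum of terms
\begin{equation}\label{rep}
\int_{\R^3}\gamma(z)\,w_1^{k_1}(x-z_1)\,\overline{w_2^{k_2}(x-z_2)}\,w_3^{k_3}(x-z_3)\,d\nu(z),\qquad|\gamma|\les1.
\end{equation}
The superscripts denote components, and only $\gamma$ depends on the intervals. The finite measure $\nu$ is the sum of $\langle z\rangle^{-4}dz$ and the image of $|V(x)|dx$ under $x\mapsto(x,x,0)$.

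We call a triple $(j_1,j_2,j_3)\in\Z^3$ \emph{far} if its diameter is at least $H_0$. For a set $\Gamma$ of far triples, put
$$F_\Gamma:=\sum_\Gamma\cN(P_{j_1}U^1,P_{j_2}U^2,P_{j_3}U^3).$$
A triple contributes to $P_nF_\Gamma$ only if
\begin{equation}\label{freq}
|j_1-j_2+j_3-n|\le4.
\end{equation}

\begin{thm}\label{tri}
Let $a^i_j=\|P_jU^i\|_{Z_j}$ belong to $l^p$ for $i=1,2,3$. There is a sequence $b$ with
\begin{equation}\label{t1}
\|b\|_{p,s}\les\mu_0\sum_{i}\|a^i\|_{p,s}\prod_{k\ne i}\|a^k\|_{l^p}
\end{equation}
such that, for every set $\Gamma$ of far triples and every $n$,
\begin{gather}
\sum_{\mu\ge1\text{ dyadic}}\mu^{-1/2}\|Q_\mu P_nF_\Gamma\|_{L^2L^2}\le b_n,\label{t2}\\
\iint|Q_\mu P_nF_\Gamma||\psi|\le\mu^{1/2}b_n\|\psi\|_{S_l}\qquad\text{if }|l-n|\le H_0/10.\label{t3}
\end{gather}
\end{thm}

\pf{Theorem \ref{tri}} By \eqref{rep} and translation invariance, we may treat $\cN$ as a product of scalar functions, with bounded coefficients depending on the triple.

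Let $\Delta_i$ be the distance between the two indices other than $j_i$. Sort the far triples into classes by the conditions
$$H\le\max_i\Delta_i<2H,\qquad\Delta\le1+\min_i\Delta_i<2\Delta,$$
with $H/H_0$ and $\Delta$ dyadic, and by the first index at which the minimum is attained. The other two distances are at least $H/2$.

For given $n$, a class has $O(H\Delta)$ triples satisfying \eqref{freq}. Summing over these, define
$$b'_n:=\Big(\frac1{H\Delta}\sum(a^1_{j_1}a^2_{j_2}a^3_{j_3})^2\Big)^{1/2}\les\Big(\frac1{H\Delta}\sum(a^1_{j_1}a^2_{j_2}a^3_{j_3})^p\Big)^{1/p}.$$
Each triple occurs for at most nine values of $n$, and $\langle n\rangle\les\max_i\langle j_i\rangle$. Since $\sum_{H,\Delta}(\ln H)^2(H\Delta)^{-1/p}<\infty$, the sequence
$$b_n:=C\mu_0\sum_{\text{classes}}(\ln H)^2b'_n$$
satisfies \eqref{t1}.

Let $F'$ be the contribution of one class to $P_nF_\Gamma$. Either $\Delta_1$ or $\Delta_3$ is at least $H/2$, say $\Delta_3=|j_1-j_2|$. Then $|j_3-l|\ge H/4$ by \eqref{freq}. Apply Corollary \ref{bil} once, respectively twice, to each triple, and sum by the Cauchy--Schwarz inequality. This gives
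\begin{equation}\label{crude}
\|F'\|_{L^2L^2}\les H^2b'_n,\qquad\Big|\iint F'\cdot\bar\psi\Big|\les\Delta\,b'_n\|\psi\|_{S_l}.
\end{equation}
We now show that, if $\psi$ has spectrum in $[n-1,n+1]$ and modulation at most $2\mu$, then
\begin{equation}\label{goal}
\Big|\iint F''\cdot\bar\psi\Big|\les\mu_0\mu^{1/2}\ln H\;b'_n\min\big(\|\psi\|_{S_l},\|\psi\|_{L^2L^2}\big).
\end{equation}
Here $F''$ is the sum over the triples of $\Gamma$ in the class that satisfy \eqref{freq}, so that $F'=P_nF''$. The proof of \eqref{crude} applies equally to $F''$.

\hd{Case 1:} $\Delta<\mu_0$. The second bound in \eqref{crude} gives the estimate with $\|\psi\|_{S_l}$. Taking $l=n$ and using Proposition \ref{lin}(ii) gives the estimate with $\|\psi\|_{L^2L^2}$.

\medskip
In the remaining cases $\Delta\ge\mu_0$. Each $\Delta_i$ is then constant on the class up to a bounded factor, and $\Delta_1\Delta_2\Delta_3\approx H^2\Delta$. By \eqref{freq}, the index $j_i$ takes $O(N_i)$ values, where
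$$N_1=\Delta_1,\qquad N_2=H,\qquad N_3=\Delta_3.$$
Once $j_i$ is fixed, the other two indices have their sum (if $i=2$) or their difference (if $i=1,3$) in a set of nine values. Thus Lemma \ref{restr} applies to these two factors.

\hd{Case 2:} $\Delta\ge\mu_0$ and $H\Delta\le C\mu$. Then $\Delta\les\mu^{1/2}$, and \eqref{crude} gives the estimate with $\|\psi\|_{S_l}$. For the other estimate, put $P_{j_1}U^1$ in $L^\infty L^\infty$, apply Lemma \ref{restr}, and use Cauchy--Schwarz in $j_1$:
$$\|F''\|_{L^2L^2}\les\ln H\,(N_1/\Delta_1)^{1/2}(H\Delta)^{1/2}b'_n\les\mu^{1/2}\ln H\;b'_n.$$

\hd{Case 3:} $\Delta\ge\mu_0$ and $H\Delta>C\mu$, with $C$ large. We have
\begin{equation}\label{res}
\xi_1^2-\xi_2^2+\xi_3^2-(\xi_1-\xi_2+\xi_3)^2=-2(\xi_1-\xi_2)(\xi_3-\xi_2),
\end{equation}
and this has size $\Omega\approx\Delta_1\Delta_3\gtrsim H\Delta$. So the integral vanishes if all three inputs carry $Q_{\le c\Omega}$, for a small constant $c$. It is therefore a sum of three terms. In the $i$-th term the $i$-th input carries $Q_{>c\Omega}$, and the earlier inputs carry $Q_{\le c\Omega}$.

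Note that $c\Omega\ge\mu_0$. Put the $i$-th input in $L^2L^2$ and $\psi$ in $L^\infty L^\infty$, and apply Lemma \ref{restr} to the other two inputs. After Cauchy--Schwarz in $j_i$, the term is bounded by a constant times
$$\ln H\Big(\frac{N_i\,H\Delta}{\Omega\,\Delta_i}\Big)^{1/2}b'_n\|\psi\|_{L^\infty L^\infty}\les\ln H\;b'_n\|\psi\|_{L^\infty L^\infty}.$$
By Bernstein's inequality, $\|\psi\|_{L^\infty L^\infty}\les\min(\|\psi\|_{S_l},\mu^{1/2}\|\psi\|_{L^2L^2})$. This proves \eqref{goal}.

\medskip
To obtain \eqref{t2}, use \eqref{goal} and duality for $\mu\le H^4$, and the first bound in \eqref{crude} for $\mu>H^4$. To obtain \eqref{t3}, apply \eqref{goal} to $Q_\mu P_n\psi'$, where $\psi'$ is any bounded, compactly supported function with $|\psi'|\le|\psi|$. By Proposition \ref{lin}(i), this test function has $S_l$ norm $O(\|\psi\|_{S_l})$.\epf

\section{Concave Envelopes and the Flux of Mass}

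The goal of this section and the next is the following improvement of an $S_0$ bound.

\begin{thm}\label{window}
Let $0<T\le\eps^{-K}$ and $0<m\le\eps$. Let $v\in C^1([0,T];L^2)$ have spectrum in $[-4H_0,4H_0]$, and let $f\in C([0,T];L^2)$. Assume that the spatial Fourier transform of $\cL v-F(v)-f$ vanishes on $[-W_1,W_1]$, and that
\begin{gather}
\|v\|_{L^\infty L^2}^2\le m,\qquad\sup_j\|\one_{[0,T]}P_jv\|_{S_j}^2\le m,\label{h1}\\
\sup_z\int_0^T\!\!\int|f(t,x)||v_{0,W_1}(t,x-z)|\,dxdt\le\eps m.\label{h2}
\end{gather}
Then $\|\one_{[0,T]}P_0v\|_{S_0}^2\les\|v(0)\|_{L^2}^2+\eta m$.
\end{thm}

We keep these hypotheses until the end of Section 6. The concentration of mass near a frequency $c$ is measured by
$$\cM(t,c,r):=\sup_{R\ge r}\frac1R\int_{|\xi-c|\le R}|\hat v(t,\xi)|^2d\xi.$$
This is continuous in $t$ and nonincreasing in $r$, and
\begin{equation}\label{Mcomp}
\cM(t,c',r')\les\cM(t,c,r)\qquad\text{if }r+|c-c'|\les r'.
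\end{equation}
We call $(c,c',r)$ \emph{separated} if $5r\le|c-c'|\le Lr$. Let $B(\delta,W)$ be the supremum of
\begin{equation}\label{Bdef}
\int_{\{t\in[0,T]:\ \cM(t,c,r)\le\delta\}}\int|v_{c,r}(t,x)|^2|v_{c',r}(t,x-z)|^2dxdt
\end{equation}
over all $z\in\R$ and all separated $(c,c',r)$ with $|c|\le W$ or $r\ge3A$. We have two preliminary bounds:
\begin{equation}\label{Btriv}
\eqref{Bdef}\les Tm^2\min(r,1)\quad\text{always},\qquad\eqref{Bdef}\les m^2\quad\text{if }r\ge3A.
\end{equation}
The first is Bernstein's inequality. The second follows from \eqref{h1} and Corollary \ref{bil}, since $v$ has $O(1)$ nonzero pieces $P_jv$.

The conservation laws enter only through the next lemma.

\begin{lem}\label{mom}
Let $e\in\R$, and let $w$ have spectrum within distance $O(1)$ of $e$. Then
$$\im\big(F(w)\cdot\overline{(D-e)w}\big)=\partial_x\mathcal J_e(w,w,w,w),$$
where $\mathcal J_e$ is real multilinear and $|\mathcal J_e(w_1,\dots,w_4)(x)|\le\int\prod_i|w_i(x-z_i)|\,d\nu'(z)$. The measure $\nu'$ has mass $O(1)$ and does not depend on $e$.
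\end{lem}

\pf{Lemma \ref{mom}} The contribution of $\cN_0$ is a form in $w,\bar w,w,\bar w$ with a smooth symbol. Symmetrize this symbol in the two copies of $w$ and in the two copies of $\bar w$. The integral of the form over $x$ is zero for every $w$. By polarization, the symbol vanishes on the hyperplane $\xi_1-\xi_2+\xi_3-\xi_4=0$. Divide it by $i(\xi_1-\xi_2+\xi_3-\xi_4)$ and cut off smoothly to $|\xi_i-e|\les1$. The result is the symbol of $\mathcal J_e$, and its kernel is $O(\langle z\rangle^{-5})$, uniformly in $e$.

With $\varrho=|w|^2$, the Hartree term contributes $\frac12(V*\varrho)\varrho_x$. Since $V'$ is odd, this is the derivative of
$$\frac12(V*\varrho)\varrho+\frac14\int_0^1\!\!\int\varrho(x+\sigma z)\,\varrho(x+\sigma z-z)\,(zV')(dz)\,d\sigma,$$
which has the required form.\epf

The following lemma is the central step. It gives a local conservation law for a corrected mass. Its source involves only separated frequencies, and only those times at which $\cM$ is small there.

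\begin{lem}\label{flux}
Let $|c|\le W\le W_1-10LA$, $r_0\le r\le6A$ and $0<\delta\le\eta$. Put
$$\mathcal G=\{t\in[0,T]:\cM(t,c,r)\le\delta\},\qquad g=\vartheta_r*|v_{c,r}|^2.$$
There are bounded Lipschitz functions $\mathfrak m(t)$ and $\rho(t,y)$, a function $g^*=(|v_{c,256r}|^2)^\sharp\ge g$, and $E(t)\ge0$ with
\begin{equation}\label{f0}
\int_{\mathcal G}E\,dt\les\eta^{-2}\big(B(C\delta/\eta,W+10LA)+\eps m\big),
\end{equation}
such that for all $t\in\mathcal G$ and $y\in\R$
\begin{equation}\label{f1}
\big|\mathfrak m-\|v_{c,r}\|_{L^2}^2\big|+\Big|\rho-\int_{-\infty}^yg\Big|\les\eta\delta r,
\end{equation}
and almost everywhere on $\mathcal G\times\R$
\begin{equation}\label{f2}
|\mathfrak m_t|\le E,\qquad|\rho_y-g|\le\eta g^*,\qquad|\rho_t+2c\rho_y|\le C_0rg+\eta rg^*+E.
\end{equation}
\end{lem}

\pf{Lemma \ref{flux}} We apply a Galilean transformation to move $c$ to $0$, and translate the frequency windows with it. Put
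$$w=v_{0,256r},\qquad\chi(\xi)=\varphi(\xi/r)^2,\qquad\theta(x)=\int_{-\infty}^{y-x}\vartheta_r,\qquad\Theta=1+\lambda\theta,$$
where $\lambda$ is either $0$ or $\eta$. The spectrum of $\Theta$ lies in $[-r,r]$. On $\mathcal G$ we have $\|w\|_{L^2}^2\les\delta r$.

\hd{Step 1: The envelope.} For each $(t,y)$ define
$$h=\re\big(\hat v\cdot\overline{\widehat{\Theta v}}\big),\qquad\Psi(\xi)=\frac12\int|\xi-\zeta|h(\zeta)\,d\zeta-\frac\delta{2\eta}\xi^2.$$
Then $\Psi\in C^1$, $\Psi''=h-\delta/\eta$, and $\Psi(\xi)/|\xi|\to-\infty$ as $|\xi|\to\infty$. Let $\Psi^*$ be the least concave majorant of $\Psi$. Points where $\Psi^*=\Psi$ are \emph{contact points}. The components of the complement of the contact set are bounded intervals, which we call \emph{gaps}.

On a gap $J$ the function $\Psi^*$ is affine, and it is tangent to $\Psi$ at both endpoints. Hence
\begin{equation}\label{gap}
\int_Jh\,d\xi=\frac\delta\eta|J|.
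\end{equation}
In particular $|J|\le2m\eta/\delta$.

Let $\Pi$ be the operator which keeps a function on the contact set and interpolates it linearly across each gap. Thus $\Psi^*=\Pi\Psi$. Put $q=\Pi\chi-\chi$. Two integrations by parts on each gap give
$$\int\chi''(\Pi\Xi-\Xi)\,d\xi=\int q\,\Xi''d\xi\qquad\text{whenever }\Xi''\in L^1_{loc}.$$
We define
\begin{equation}\label{corr}
\mathcal C=\int\chi''(\Psi^*-\Psi)\,d\xi=\int q\,(h-\delta/\eta)\,d\xi,\qquad\rho^\lambda=\int\Theta|v_{0,r}|^2dx+\mathcal C,
\end{equation}
and then $\mathfrak m=\rho^0$ and $\rho=(\rho^\eta-\rho^0)/\eta$. Note that $\rho^0$ does not depend on $y$.

If $\Pi_0$ is the interpolation operator at $(t_0,y_0)$, then $\Psi^*\ge\Pi_0\Psi$ at every $(t,y)$, with equality at $(t_0,y_0)$. Moreover $h$ is a $C^1$ function of $(t,y)$ with values in $L^1$, with bounded derivatives and fixed compact support. The gaps have bounded length. It follows that $\Psi^*(\xi)$ is Lipschitz in $(t,y)$, uniformly for $|\xi|\le2r$. It also follows that $\partial\Psi^*(\xi)=(\Pi\,\partial\Psi)(\xi)$ wherever the derivative exists, for $\partial=\partial_t$ or $\partial_y$. By Fubini's theorem and dominated convergence,
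$$\partial\mathcal C=\int q\,\partial h\,d\xi\qquad\text{for almost every }(t,y).$$
So the derivatives of $\rho^\lambda$ are those of $(\cH v,v)$, \emph{computed with $q$ frozen}, where
$$\cH=\varphi(D/r)\,\Theta\,\varphi(D/r)+\tfrac12\big(\Theta\,q(D)+q(D)\,\Theta\big).$$

\hd{Step 2: Contact points and gaps.} For $|e|\les1$ and $R\ge r_0$ we claim that
\begin{equation}\label{hv}
\int_{|\xi-e|\le R}\big|h-|\hat v|^2\big|\,d\xi\les\eta\ell R\,\cM(t,e,R).
\end{equation}
By Cauchy--Schwarz it is enough to bound the norm of $\widehat{\theta v}$ in $L^2(e-R,e+R)$ by $C\ell(R\cM)^{1/2}$. The part of $v$ with frequencies within $2R$ of $e$ contributes at most $(2R\cM)^{1/2}$. Away from the origin $|\hat\theta(\zeta)|\les1/|\zeta|$. So each of the remaining $O(\ell)$ dyadic shells around $e$ contributes $O(\cM^{1/2})$ pointwise. This proves \eqref{hv}.

At a contact point $e$ we have $\Psi(e+R)+\Psi(e-R)\le2\Psi(e)$, which means that
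$$\int(R-|\xi-e|)_+\,h\,d\xi\le\delta R^2/\eta.$$
Combine this with \eqref{hv} for all $R\ge2r_0$. We get $\cM(t,e,r_0)\le4\delta/\eta+C\eta\ell\,\cM(t,e,r_0)$, and hence
\begin{equation}\label{good}
\cM(t,e,r_0)\le8\delta/\eta\qquad\text{at every contact point }e\in[-3r,3r].
\end{equation}

From now on let $t\in\mathcal G$. By \eqref{hv}, $\int_{-R}^R|h|\les\delta R$ for $R\ge r$. If a gap $J$ meets $[-2r,2r]$, then \eqref{gap} gives $|J|\les\eta(r+|J|)$, so $|J|\les\eta r$. Summing \eqref{gap} over these gaps shows that their total length is also $O(\eta r)$.

The function $q$ vanishes outside these gaps, so it is supported in $[-3r,3r]$. It satisfies $|q|\les\eta^2$. Now \eqref{corr} gives $|\mathcal C|\les\eta^2\delta r$, and \eqref{f1} follows.

Write $\chi$ as a difference of two convex functions with Lipschitz constant $O(1/r)$. The operator $\Pi$ preserves convexity and Lipschitz bounds. Hence $\pi=(\Pi\chi)''$ is a measure of total variation $O(1/r)$. It is carried by the contact points in $[-3r,3r]$, and
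\begin{equation}\label{kinks}
\Pi\chi(\xi)=\int(\xi-e)_+\,d\pi(e).
\end{equation}
The bounds on $q$ and $q''$ show that the kernel of $q(D)$ is $O(r\min(\eta^2,|rx|^{-2}))$. This majorant has integral $O(\eta)$, so
\begin{equation}\label{qsmall}
|q(D)w|+r^{-1}|\partial_xq(D)w|\le\eta|w|^\sharp.
\end{equation}
Also $|\cH\psi|\le|\psi|^\sharp$ for every $\psi$. The input and output frequencies of $\cH$ lie in $[-4r,4r]$.

\hd{Step 3: The linear terms.} By Step 1,
\begin{align*}
\partial_y\rho^\lambda&=\lambda g+\lambda\,\vartheta_r*\re\big(q(D)w\cdot\bar w\big),\\
\partial_t\rho^\lambda&=2\re(iw_{xx},\cH w)+2\im(F(v)+f,\cH w).
\end{align*}
The first line and \eqref{qsmall} give the bound for $\rho_y$. By \eqref{cons}, an integration by parts, \eqref{bern} and \eqref{qsmall},
$$|2\re(iw_{xx},\cH w)|\le\lambda(C_0rg+\eta rg^*).$$
It remains to prove that
\begin{equation}\label{nl}
|\im(F(v)+f,\cH w)|\le\lambda\delta r\,(|w|^2)^\sharp(y)+E_0(t),
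\end{equation}
where $E_0$ does not depend on $y$ and
$$\int_{\mathcal G}E_0\,dt\les\ell\,B(C\delta/\eta,W+10LA)+\eps m.$$
Since $\delta\le\eta$, this yields \eqref{f0} and \eqref{f2} with $E=4E_0/\eta$, after enlarging $g^*$.

\hd{Step 4: The nonlinear terms.} A \emph{block} of size $R'$ with centre $c_1\in R'\Z$ is a function with spectrum in $[c_1-R',c_1+R']$ that is bounded pointwise by $|v_{c_1,R'}|^\sharp$. We split functions into blocks with the multipliers $\beta(D/R'-j)$. Put
$$\mathcal D(c_1,c_2,R')=\int|v_{c_1,R'}|^2\,(|v_{c_2,R'}|^2)^\sharp\,dx.$$

\begin{claim}\label{spread}
Let $w_1,\dots,w_4$ be blocks of size $R'$ whose centres $c_i$ form a set of diameter between $25R'$ and $10^3R'$. Let $\Xi$ be bounded, with spectrum in $[-R',R']$. Then
$$\Big|\int\Xi\,\cN(w_1,w_2,w_3)\cdot\bar w_4\,dx\Big|\les\|\Xi\|_{L^\infty}\sum_{(c_i,c_k,R')\text{ separated}}\mathcal D(c_i,c_k,R').$$
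\end{claim}

\pf{Claim \ref{spread}} The integral vanishes unless $|c_1-c_2+c_3-c_4|\le5R'$. In that case the diameter is at most $|c_1-c_2|+|c_3-c_2|+5R'$. So one of these two distances is at least $10R'$, and the complementary pair of centres is at distance at least $5R'$. Apply \eqref{rep} and Cauchy--Schwarz with this pairing.\epf

We divide the left side of \eqref{nl} into four contributions.

\hd{(a) The source $f$.} We have $|(f,\cH w)|\le\int|f|\,|v_{0,W_1}|^\sharp dx$, with the window taken in the original coordinates. By \eqref{h2} the time integral is $O(\eps m)$.

\hd{(b) The difference $F(v)-F(w)$.} Write it as the sum of $F(v_{0,2R})-F(v_{0,R})$ over $R=256r,512r,\dots$. Only $O(\ell)$ terms are nonzero. Each is a sum of three trilinear expressions having $v_{0,2R}-v_{0,R}$ as one input.

Split the inputs into blocks of size $R'=R/64$. All centres lie within $257R'$ of $0$, and one of them is at distance at least $63R'$. The function $\cH w$ is a block with centre $0$. Hence Claim \ref{spread} applies. By \eqref{Mcomp}, $\cM(t,c_i,R')\les\delta$ on $\mathcal G$. If $R'<3A$, the centres lie within $10LA$ of $0$. So the integral over $\mathcal G$ of the resulting bound is $O(\ell B(C\delta,W+10LA))$.

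\hd{(c) The commutators.} We have
$$\cH=\Theta\,(\Pi\chi)(D)+[\varphi(D/r),\Theta]\,\varphi(D/r)+\tfrac12[q(D),\Theta].$$
Both commutators have kernels bounded by $C\lambda r\langle r(x-x')\rangle^{-2}|\theta(x)-\theta(x')|$. If $|x-x'|\le|x-y|/2$, then $|\theta(x)-\theta(x')|\les r|x-x'|\langle r(x-y)\rangle^{-2}$. Otherwise we bound this difference by $1$. So the kernels have $L^2_{x'}$ norm $O(\lambda r^{1/2}\langle r(x-y)\rangle^{-3/2})$.

By \eqref{rep} and Bernstein's inequality, $|F(w)|\le r^{1/2}\|w\|_{L^2}(|w|^2)^\sharp$. The commutators therefore contribute to $(F(w),\cH w)$ at most
$$C\lambda\|w\|_{L^2}^2\int r\langle r(x-y)\rangle^{-3/2}(|w|^2)^\sharp(x)\,dx\le\lambda\delta r\,(|w|^2)^\sharp(y).$$

\hd{(d) The main term.} By \eqref{kinks}, what remains is $\int\Lambda_e(w)\,d\pi(e)$, where
$$\Lambda_e(w)=\im\int\Theta\,F(w)\cdot\overline{(D-e)_+w}\,dx.$$
Fix a contact point $e\in[-3r,3r]$. We also write $\Lambda_e$ for the symmetric real four-linear form with this diagonal.

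We have $w=w_{e,2^{10}r}$. Choose $R_0\in[r_0,2r_0)$ such that $r/R_0$ is a power of two. Bernstein's inequality gives $|\Lambda_e(w_{e,R_0})|\les r_0^2m^2$. This contributes $O(r_0m^2)$ to $E_0$, and $Tr_0m^2\le\eps m$.

For $R=R_0,2R_0,\dots,2^9r$, expand $\Lambda_e(w_{e,2R})-\Lambda_e(w_{e,R})$ and split the arguments into blocks of size $R'=R/64$. We obtain $O(1)$ terms $\Lambda_e(w_1,w_2,w_3,w_4)$. All centres lie within $257R'$ of $e$, and $|c_1-e|\ge63R'$.

The symbol $R^{-1}(\xi-e)_+\beta((\xi-c_i)/R')$ is bounded, and its second derivative has total variation $O(1/R)$. Its kernel is thus $O(R\langle Rx\rangle^{-2})$, uniformly in $e$. Hence $R^{-1}(D-e)_+w_i$ is again a block. All these blocks are bounded by $|w|^\sharp$ and by $C(R\delta r)^{1/2}$. None of the averaging measures depends on $e$.

Suppose first that the centres have diameter less than $25R'$. Then all four spectra lie on the same side of $e$. To the left of $e$ the form vanishes. On functions with spectrum to the right of $e$, Lemma \ref{mom} identifies it with the symmetrization of $-\int\Theta_x\mathcal J_e\,dx$. In both cases
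\begin{equation}\label{same}
|\Lambda_e(w_1,w_2,w_3,w_4)|\le\lambda R\,\delta r\,(|w|^2)^\sharp(y).
\end{equation}

Suppose next that the diameter is at least $25R'$. Write $\Theta=\Xi+(\Theta-\Xi)$ with $\Xi=\varphi(2D/R')\Theta$. Since $|\Theta-\Xi|\le R^{-1}|\Theta_x|^\sharp$, the second part again obeys \eqref{same}. To the first part we apply Claim \ref{spread}, for each ordering of the blocks. By \eqref{good} and \eqref{Mcomp}, all centres satisfy $\cM(t,c_i,R')\le C\delta/\eta$. So this part is at most
\begin{equation}\label{diss}
CR\sum\one_{\{\cM(t,c_1,R')\le C\delta/\eta\}}\,\mathcal D(c_1,c_2,R'),
\end{equation}
where the sum is over all separated $(c_1,c_2,R')$ with $c_1,c_2\in R'\Z$ and $|c_1|\le2100r$.

The expression \eqref{diss} depends on neither $e$ nor $y$. It has $O(r/R)$ terms, and $2100r\le10LA$. Hence its time integral is $O(rB(C\delta/\eta,W+10LA))$.

Finally, sum \eqref{same} and \eqref{diss} over the $O(\ell)$ values of $R$, using $\sum R\les r$. Then integrate against $|\pi|$, which has mass $O(1/r)$. This proves \eqref{nl}, and with it the lemma.\epf

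\section{Iteration and Proof of Theorem \ref{window}}

Put $\delta_*=\eps^{-1/5}m$, so that $\delta_*\le\eps^{4/5}$.

\begin{lem}\label{step}
Let $m\le\delta\le\delta_*$ and $W'=W+20LA\le W_1$. Then
$$B(\delta,W)\les\delta^2+\eps m+\eta B(C\delta,W')+\delta\eta^{-3}B(C\delta/\eta,W').$$
\end{lem}

\pf{Lemma \ref{step}} By \eqref{Btriv}, we need to bound \eqref{Bdef} only for $2Lr_0\le r<3A$. Split both factors into blocks of size $r/(2L)$. Two resulting centres $c_1,c'_1$ are at distance $Lr_1$, where $r/(2L)\le r_1\le2r$. The two blocks are bounded by $|v_{c_1,r_1}|^\sharp$ and $|v_{c'_1,r_1}|^\sharp$. By \eqref{Mcomp}, after multiplying $\delta$ by a constant we may therefore assume that
$$|c-c'|=Lr,\qquad r_0\le r\le6A,\qquad|c|,|c'|\le W+10LA.$$
Write $\mathcal E=\eta^{-2}(B(C\delta/\eta,W')+\eps m)$.

We cover $\{t:\cM(t,c,r)\le\delta\}$ by disjoint closed intervals $I_1,\dots,I_k$. Each begins at the first remaining time with $\cM(t,c,r)\le\delta$. It ends when $\cM(t,c,r)$ reaches $100\delta$, or at $T$. By uniform continuity, $k$ is finite. On these intervals $\cM(t,c',r)\les\delta$ as well.

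We first bound $k$. At the end of $I_i$, $i<k$, the mass in $[c-R,c+R]$ is at least $99\delta R$ for some $R\ge r$. Necessarily $R\le1/99$, since $m\le\delta$. Take $R_1\in[R,2R)$ such that $R_1/r$ is a power of two. During $I_i$ the quantity $\|v_{c,R_1}\|_{L^2}^2$ rises from at most $2\delta R_1$ to at least $49\delta R_1$.

Apply Lemma \ref{flux} at scale $R_1$ and level $100\delta$. The corresponding $\mathfrak m$ rises by at least $\delta r$, so $\int_{I_i}E\ge\delta r$. There are $O(\ell)$ possible values of $R_1$. Hence
\begin{equation}\label{count}
k\les1+\ell\mathcal E/(\delta r).
\end{equation}

Now apply Lemma \ref{flux} at scale $r$ and level $C\delta$, with centres $c$ and $c'$. Mark the functions belonging to $c'$ with a prime, and translate them by $z$. With $\pm$ the sign of $c'-c$, \eqref{f2} gives on each $I_i\times\R$
$$\pm(\rho_t\rho'_y-\rho_y\rho'_t)\ge2(L-C_0)r\,gg'-C\eta r\,g^*g'^*-C(Eg'^*+E'g^*).$$
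On these intervals $\rho$, $\int g^*dy$ and $\int g'^*dy$ are all $O(\delta r)$. We apply Proposition \ref{jac} on each $I_i$ and sum:
$$r\sum_i\iint_{I_i\times\R}gg'\les k(\delta r)^2+\delta r\mathcal E+\eta r\sum_i\iint_{I_i\times\R}g^*g'^*.$$
The triple $(c,c',256r)$ is separated, so the last sum is $O(B(C\delta,W'))$. By \eqref{bern} and \eqref{count},
$$\eqref{Bdef}\les\delta^2r+\ell\delta\mathcal E+\eta B(C\delta,W').$$
Since $\ell\le1/\eta$ and $\delta\eta^{-3}\le1$, this is the desired bound.\epf

\pf{Theorem \ref{window}} Define
$$Y(\delta)=m\big(\eps^{1/2}+\eps^{-K}(\delta/\delta_*)^N\big),\qquad X(W)=\sup_{\delta\ge m}\frac{B(\delta,W)}{Y(\delta)}.$$
By \eqref{Btriv}, $X(W_1)\le\eps^{-K}$, and the ratio is at most $1$ when $\delta\ge\delta_*$. When $\delta\le\delta_*$ we have
$$\delta^2+\eps m\les\eps^{1/10}Y(\delta),\qquad Y(C\delta)\les Y(\delta),\qquad\delta\eta^{-3}Y(C\delta/\eta)\les\eta Y(\delta).$$
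The last bound holds because $\eta^{N+4}\ge\eps^{3/5}$. Lemma \ref{step} thus gives
$$X(W)\le1+C\eta X(W+20LA).$$
After $n_*$ iterations we get $X(20LA)\le3$. Since $\eta^{-N}=\eps^{-1/2}$ and $N/5=2K+2$, it follows that
$$B(Cm/\eta,20LA)\les\eps^{1/2}m.$$

Now apply Lemma \ref{flux} with $r=1$, $\delta=m$ and integer centres $j$, $|j|\le513n_*$. Here $\mathcal G=[0,T]$. Denote the resulting functions by $\rho_j,g_j,g^*_j,E_j$. Then $\int E_j\les\eta m$. By \eqref{f1} and the bound on $\mathfrak m_t$,
\begin{equation}\label{cost}
\|\rho_j\|_{L^\infty}+\|E_j\|_{L^1}\les\|v(0)\|_{L^2}^2+\eta m.
\end{equation}

To obtain \eqref{cert} we must still remove the errors $\eta g^*_j$. By \eqref{bern},
$$\eta g^*_j\le(\cR g)_j:=\eta\sum_{|i-j|\le513}\kappa*g_i$$
for a positive measure $\kappa$ of mass $O(1)$. By \eqref{f2} and the choice of $A$,
$$\partial_y\rho_j\ge g_j-(\cR g)_j,\qquad|\partial_t\rho_j|\le\tfrac A3\big(g_j+(\cR g)_j\big)+E_j.$$
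We also use the uncorrected functions $\rho^\circ_j=\int_{-\infty}^yg_j$, which are bounded by $m$. By \eqref{bern}, \eqref{cons} and \eqref{h2},
$$|\partial_t\rho^\circ_j|\le\tfrac A3g_j+E^\circ_j,\qquad\|E^\circ_j\|_{L^1}\les Tm^2+\eps m\les\eps^{1-K}m.$$
Put
$$\tilde\rho=\sum_{k=0}^{n_*-1}\big((2\cR)^k\rho\big)_0+\big((2\cR)^{n_*}\rho^\circ\big)_0,\qquad\Sigma=\sum_{k=0}^{n_*}\big((2\cR)^kg\big)_0.$$
The operator $\cR$ is positive and commutes with derivatives. Therefore
$$\tilde\rho_y\ge\tfrac12\Sigma\gtrsim|P_0v|^2,\qquad|\tilde\rho_t|\le\tfrac A2\Sigma+\tilde E\le A\tilde\rho_y+\tilde E,$$
where $\tilde E(t)$ is the corresponding combination of the $E_j$ and $E^\circ_j$. By \eqref{cost} and $(C\eta)^{n_*}\le\eps^K$,
$$\|\tilde\rho\|_{L^\infty}+\|\tilde E\|_{L^1}\les\|v(0)\|_{L^2}^2+\eta m.$$
Extend $\tilde\rho$ continuously, constant in time outside $[0,T]$. A fixed multiple of $(\tilde\rho,\tilde E)$ then satisfies \eqref{cert} for $\one_{[0,T]}P_0v$.\epf

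\section{Proof of Theorem \ref{long} and Theorem \ref{global}}

By \eqref{rep} and the inequalities of Bernstein and Young, $\cN$ is bounded on $H^k$ for $k\ge1$, and $\|F(u)\|_{H^k}\les_k\|u\|_{H^1}^2\|u\|_{H^k}$. So data in $H^\infty$ have $H^\infty$ solutions, which persist as long as the $H^1$ norm stays bounded. The map $u(t)\mapsto\overline{u(-t)}$ preserves our classes of equations, so we consider only positive times.

\begin{prop}\label{boot}
Let $u$ be an $H^\infty$ solution on $[0,T]$, $0<T\le\eps^{-K}$. Put $U=\one_{[0,T]}u$, $a_n=\|P_nU\|_{Z_n}$ and $a^0_n=\|P_nu_0\|_{L^2}$. If $\|a\|_{l^p}\le\eps^{3/4}$, then
$$\|a\|_{p,s}\les\|a^0\|_{p,s},\qquad s=0,2.$$
\end{prop}

\pf{Proposition \ref{boot}} The left side is finite by Proposition \ref{lin}(iii). Apply Theorem \ref{tri} with all inputs equal to $U$. Then $\|b\|_{p,s}\les\eps\|a\|_{p,s}$. Hence the sequence
$$\tilde a_n=\sum_{|j-n|\le4H_0}(a_j+\eps^{-1}b_j)$$
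satisfies $\|\tilde a\|_{p,s}\les\|a\|_{p,s}$. It suffices to prove that
\begin{equation}\label{close}
a_n\les\sum_{|j-n|\le3H_0}a^0_j+\eta^{1/2}\tilde a_n,
\end{equation}
since the last term can then be absorbed. We may assume $\tilde a_n>0$.

\hd{The $S_n$ norm.} Put $\tilde U=\sum_{|j-n|\le3H_0}P_jU$ and $P=\sum_{|j-n|\le W_1}P_j$. A triple that contributes to $P(F(U)-F(\tilde U))$ has an index with $|j_i-n|>3H_0$, while $|j_1-j_2+j_3-n|\le W_1+4$. Such a triple is far. So $P(F(U)-F(\tilde U))=PF_\Gamma$ for a set $\Gamma$ of far triples. Define
$$\phi=\sum_{\mu\ge2}\cL^{-1}Q_\mu PF_\Gamma,\qquad v=\tilde U-\phi,\qquad f=F(\tilde U)-F(v)+Q_1PF_\Gamma.$$
Then $v\in C^1([0,T];L^2)$. For $t\in[0,T]$ we have $\cL v=F(v)+f$ at frequencies in $[n-W_1,n+W_1]$.

By \eqref{t2} and Proposition \ref{lin}(ii), for all $j$,
$$\|P_j\phi\|_{S_j}\les\eps\tilde a_n,\qquad\|P_jv\|_{S_j}\les\tilde a_n.$$
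By \eqref{t3} and Proposition \ref{lin}(i),
$$\iint\big(|\phi|+|Q_1PF_\Gamma|\big)|\psi|\les\eps\tilde a_n\|\psi\|_{S_l}\qquad\text{for }|l-n|\le2W_1+1.$$
By \eqref{rep}, $|F(\tilde U)-F(v)|\le|\phi|^\sharp$. Taking for $\psi$ the translates of $P_lv_{n,W_1}$, we get
$$\sup_z\iint|f(t,x)||v_{n,W_1}(t,x-z)|\,dxdt\les\eps\tilde a_n^2.$$
After a Galilean transformation, Theorem \ref{window} therefore applies with $m=C\tilde a_n^2\le\eps$. Since $P_nU=\one_{[0,T]}(P_nv+P_n\phi)$, it bounds $\|P_nU\|_{S_n}$ by the right side of \eqref{close}.

\hd{The modulation norm.} It is enough to show, for dyadic $\mu$, that
$$\|Q_\mu P_nU\|_{L^2L^2}\les\omega(\mu)\big(\|P_nU\|_{S_n}+\eps\tilde a_n\big).$$
For $\mu\le100H_0^2$ this follows from $T^{1/2}\le\mu_0^K\les\omega(\mu)$. For larger $\mu$ we use $\|Q_\mu P_nU\|_{L^2L^2}\les\mu^{-1}\|Q_\mu P_n\cL U\|_{L^2L^2}$ and
$$\cL U=F(U)+i\delta_{t=0}\,u(0)-i\delta_{t=T}\,u(T).$$
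The two boundary terms contribute $O(\mu^{-1/2}\|P_nU\|_{S_n})$. The far triples contribute $O(\mu^{-1/2}b_n)$, by \eqref{t2}.

There remain $O(1)$ triples, with all indices within $3H_0$ of $n$. By \eqref{res}, such a term is annihilated by $Q_\mu$ if all its inputs carry $Q_{\le\mu/16}$. Put the input of high modulation in $L^2L^2$ and the other two in $L^\infty L^\infty$. The contribution is $O(\eps^{3/2}\omega(\mu)\tilde a_n)$. This proves \eqref{close}.\epf

\pf{Theorem \ref{long}} Let $T^*\le\eps^{-K}$ be less than the maximal time of existence. Choose $\tau>0$ so small that
$$\big\|\|P_nF(u)\|_{L^1(I;L^2)}\big\|_{l^p}\le\eps\qquad\text{for all }I\subset[0,T^*]\text{ with }|I|\le\tau.$$
By Proposition \ref{lin}(iii), the hypothesis of Proposition \ref{boot} holds for $T\le\tau$. Whenever it holds at $T$, the proposition gives $\|a\|_{l^p}\les\eps$. Proposition \ref{lin}(iii) then shows that the hypothesis holds at $\min(T+\tau,T^*)$. By induction, the conclusion of Proposition \ref{boot} holds at $T^*$.

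The case $s=2$ bounds the $H^1$ norm independently of $T^*$, so the solution exists up to $\eps^{-K}$. The case $s=0$ and Corollary \ref{bil} give the stated estimates, after multiplying $a$ by a constant.

Let $u,u'$ be two such solutions, and let $I\subset[0,\eps^{-K}]$ be an interval of length at most one with left endpoint $t_0$. Put $a'_n=\|\one_IP_n(u-u')\|_{Z_n}$. The function $\one_I(F(u)-F(u'))$ is a sum of three trilinear terms, each having $\one_I(u-u')$ as one input. By \eqref{t2} and Proposition \ref{lin}(ii), the far part of each, projected by $P_n$, has the form $\cL\phi_n+f_n$ with
$$\|\phi_n\|_{Z_n}+\|f_n\|_{L^2L^2}\les b_n.$$
The other triples are estimated in $L^1(I;L^2)$ by \eqref{rep}. Proposition \ref{lin}(iii) and \eqref{t1} give
$$\|a'\|_{l^p}\les\|(u-u')(t_0)\|_{M_{2,p}}+\mu_0\eps^2\|a'\|_{l^p}.$$
We absorb the last term and iterate over finitely many intervals. So the solution map is Lipschitz on the $H^\infty$ data in the ball, and these are dense in it.\epf

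\pf{Theorem \ref{global}} First let $u_0\in H^\infty$. For an integer $\lambda\ge1$ put $u^\lambda(t,x)=\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$. The constants of Theorem \ref{long} are the same for all the rescaled equations. We have
$$\int_n^{n+1}|\widehat{u^\lambda}(\lambda^2t,\xi)|^2d\xi=\lambda^{-1}\int_{\lambda n}^{\lambda(n+1)}|\hat u(t,\xi)|^2d\xi.$$
As in \cite{OW}, H\"older's inequality and $l^2\subset l^p$ give
$$\lambda^{-1/2}\|u(t)\|_{M_{2,p}}\les\|u^\lambda(\lambda^2t)\|_{M_{2,p}}\les\lambda^{-1/p}\|u(t)\|_{M_{2,p}}.$$

Given $\sigma>0$, fix an integer $K\ge2p(2+1/\sigma)$ and put $\eps=\lambda^{-1/(2p)}$. There is $\lambda_0\ge1$, depending only on $F,p,\sigma$ and a bound for $\|u_0\|_{M_{2,p}}$, such that $\|u^\lambda(0)\|_{M_{2,p}}\le\eps\le\eps_0$ for all $\lambda\ge\lambda_0$.

Given $t$, take $\lambda=\lceil\lambda_0(1+|t|)^\sigma\rceil$. Then $\eps^{-K}\ge\lambda^{2+1/\sigma}\ge\lambda^2|t|$. By Theorem \ref{long}, the solution $u$ exists up to time $t$, and
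$$\|u(t)\|_{M_{2,p}}\les\lambda^{1/2-1/p}\|u_0\|_{M_{2,p}}.$$
This proves \eqref{growth} for smooth data.

For general $u_0\in M_{2,p}$, take data in $H^\infty$ converging to $u_0$. Their solutions belong to $X_p$ locally in time, so they agree with those given by Theorem \ref{guo}. By \eqref{growth} they are bounded in $M_{2,p}$ on any fixed interval $[-T,T]$. The local theory therefore applies with a uniform time step. After finitely many steps it shows that they converge in $C([-T,T];M_{2,p})$ to a continuation of the local solution with data $u_0$. The same iteration gives the Lipschitz dependence, and \eqref{growth} passes to the limit.\epf

\begin{thebibliography}{99}

\bibitem{BDS} D. G. Bhimani, D. Dhingra and V. K. Sohani, On 1D mass subcritical nonlinear Schr\"odinger and Hartree equations in modulation spaces $M^{p,p'}$ $(p<2)$, arXiv:2504.13817.

\bibitem{Co} A. C\'ordoba, Geometric Fourier analysis, Ann. Inst. Fourier 32 (1982), 215--226.

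\bibitem{Fe} C. Fefferman, A note on spherical summation multipliers, Israel J. Math. 15 (1973), 44--52.

\bibitem{Gr} A. Gr\"unrock, Bi- and trilinear Schr\"odinger estimates in one space dimension with applications to cubic NLS and DNLS, Int. Math. Res. Not. (2005), 2525--2558.

\bibitem{Guo} S. Guo, On the 1D cubic nonlinear Schr\"odinger equation in an almost critical space, J. Fourier Anal. Appl. 23 (2017), 91--124; arXiv:1411.0503.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c{s}an, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024).

\bibitem{IMT} M. Ifrim, R. Martinez and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS, arXiv:2608.17156.

\bibitem{IT1} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, Forum Math. Pi 11 (2023).

\bibitem{IT2} M. Ifrim and D. Tataru, Long time solutions for 1D cubic dispersive equations, Part II: the focusing case, arXiv:2210.17007.

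\bibitem{Kl} F. Klaus, Wellposedness of NLS in modulation spaces, J. Fourier Anal. Appl. 29 (2023).

\bibitem{OW} T. Oh and Y. Wang, Global well-posedness of the one-dimensional cubic nonlinear Schr\"odinger equation in almost critical spaces, J. Differential Equations 269 (2020), 612--640.

\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

\bibitem{Ts} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987), 115--125.

\bibitem{VV} A. Vargas and L. Vega, Global wellposedness for 1D non-linear Schr\"odinger equation for data with an infinite $L^2$ norm, J. Math. Pures Appl. 80 (2001), 1029--1044.

\bibitem{WZ} S. Wang and Y. Zhou, Physical space approach to wave equation bilinear estimates revisit, Ann. PDE 10 (2024).

\bibitem{ZS} V. E. Zakharov and E. I. Schulman, To the integrability of the system of two coupled nonlinear Schr\"odinger equations, Physica D 4 (1982), 270--274.

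\end{thebibliography}

\end{document}
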